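\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cv}{\nabla}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathsf G}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Compact non-K\"ahler singularity models]{Compact singularity models of Ricci flow that are neither Einstein nor K\"ahler}
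\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension, we construct closed shrinking gradient Ricci solitons that are not Einstein and whose holonomy is the full special orthogonal group. In particular, they are neither K\"ahler nor locally products. They are doubly-warped products over $\CP^2$ with arbitrary positive Einstein fibers of large dimension. We give two applications: \textsc{(a)} one closed manifold can carry arbitrarily many such solitons, and \textsc{(b)} the cylinders over all of them can occur as blowup limits of a single complete Ricci flow with a Type-I singularity at spatial infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Dilating a Type-I singular point of Ricci flow produces a shrinking soliton~\cite{EMT}, so one wants to know which shrinking solitons exist. On closed manifolds, the known ones have two sources, up to products and finite quotients. They are the Einstein metrics of positive scalar curvature, and the K\"ahler--Ricci solitons, such as those of Koiso~\cite{Koiso90}, Cao~\cite{Cao96}, Wang--Zhu~\cite{WZ}, and Dancer--Wang~\cite{DW}. \emph{Whether there are any others} is a long-standing question; see~\cite{Cao10,DHW}.

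There are none in dimensions two and three~\cite{Ham,Ivey}. In higher dimensions, the studies~\cite{DHW,But} of the cohomogeneity-one equations did not find one, and the deformation theory of Einstein metrics as solitons has led to rigidity theorems~\cite{PS,Kr,LZ}. On noncompact manifolds, non-K\"ahler examples were found by Angenent--Knopf~\cite{AK}.

Our starting point is the work of Carson--Isenberg--Knopf--\v Se\v sum~\cite{CIKS}, who use multiply-warped products to study singularities at spatial infinity and the stability of generalized cylinders. The solitons that appear there as blowup limits have constant warping functions. Isenberg--Knopf--Ma--\v Se\v sum~\cite{IKMS} prove that this is unavoidable for a $2$-sphere fiber over a noncompact surface, and they point out how little is known about warped-product singularity models in general.

We show that this same class of metrics contains closed singularity models of a third kind. Theorem~\ref{existence} answers the question above in all large dimensions, and Theorem~\ref{main} describes the new solitons precisely. To our knowledge, they are the first examples.

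\subsection{Manifolds}
Let $(\mc B,g_0)$ be $\CP^2$ with the Fubini--Study metric, scaled so that $\Rc[g_0]=\frac12g_0$. For $\alpha\in\{1,2\}$, let $(\mc F_\alpha,g_{\mc F_\alpha})$ be a closed connected Einstein manifold of dimension $n_\alpha$ with $\Rc[g_{\mc F_\alpha}]=\frac12g_{\mc F_\alpha}$. We order the fibers so that $n_1\leq n_2$.

A metric $g$, functions $w_1,w_2$, and a vector field $Y$ on $\mc B$ determine a metric and a vector field
\begin{equation}\label{eq:ansatz}
\bar g=g+e^{2w_1}g_{\mc F_1}+e^{2w_2}g_{\mc F_2},\qquad
\bar Y=Y+\sum_\alpha n_\alpha\cv^g w_\alpha
\end{equation}
on $\mc M=\mc B\times\mc F_1\times\mc F_2$, which has dimension $n=4+n_1+n_2$. As we check in Appendix~\ref{app:curv}, the soliton equation $\Rc[\bar g]+\frac12\mc L_{\bar Y}\bar g=\frac12\bar g$ is equivalent to the system
\begin{subequations}\label{eq:system}
\begin{align}
\Rc[g]+\tfrac12\mc L_Yg-\tfrac12g&=\sum_\alpha n_\alpha\,dw_\alpha\otimes dw_\alpha,\label{eq:base}\\
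\Delta_gw_\alpha-Y(w_\alpha)&=\tfrac12\big(e^{-2w_\alpha}-1\big),\qquad(\alpha=1,2).\label{eq:fiber}
\end{align}
\end{subequations}
The fibers enter~\eqref{eq:system} only through their dimensions. We record these by the parameters $\delta>0$ and $\theta\in(0,\pi/4]$ given by
\begin{equation}\label{eq:parameters}
\delta=\frac1{n_1}+\frac1{n_2},\qquad \tan\theta=\sqrt{\frac{n_1}{n_2}}.
\end{equation}
We set $c_1=\cos\theta$ and $c_2=\sin\theta$, so that $n_\alpha\delta c_\alpha^2=1$.

Let $\omega=e^{2\pi i/3}$. In homogeneous coordinates $[\xi_0:\xi_1:\xi_2]$ on $\mc B$, we define
\[
\zeta=\frac{|\xi_0|^2+\omega|\xi_1|^2+\omega^2|\xi_2|^2}{|\xi_0|^2+|\xi_1|^2+|\xi_2|^2},
\qquad\mbox{and}\qquad
\vp[z]=\re(\bar z\zeta)\quad\mbox{for }z\in\mb C.
\]
The functions $\vp[z]$ are the torus-invariant first eigenfunctions of $(\mc B,g_0)$.

\subsection{Main results}

\begin{theorem}\label{existence}
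There is an integer $n_*$ with the following property. If $\mc F_1$ and $\mc F_2$ are closed connected Einstein manifolds of positive scalar curvature, each of dimension at least $n_*$, then $\CP^2\times\mc F_1\times\mc F_2$ carries a shrinking gradient Ricci soliton that is not Einstein and has restricted holonomy group $\mr{SO}(n)$.

In particular, in every dimension $n\geq2n_*+4$, there is a closed simply connected shrinking soliton, of the form $\CP^2\times\mc S^p\times\mc S^q$, that is not Einstein, not K\"ahler, and not locally a Riemannian product.
\end{theorem}

We deduce Theorem~\ref{existence} from a more precise statement.

\begin{theorem}\label{main}
There exist constants $n_*$ and $C$ such that if $n_*\leq n_1\leq n_2$, then system~\eqref{eq:system} has a smooth solution with $Y=\cv^gf$ for which
\begin{equation}\label{eq:estimate}
\|g-g_0\|+\|f\|+\Big\|\frac{w_1}{\delta c_1}-\vp[z_\theta]\Big\|+\Big\|\frac{w_2}{\delta c_2}-\vp[iz_\theta]\Big\|\leq C\delta.
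\end{equation}
Here $z_\theta=-\frac58e^{i\theta/3}$, and the norms are those of $C^3(\mc B,g_0)$.

The metric $\bar g$ satisfies $\Rc[\bar g]+\bar\cv^2\bar f=\frac12\bar g$ with $\bar f=f+n_1w_1+n_2w_2$, and
\begin{equation}\label{eq:potential}
\Big\|\frac{\sqrt{n_1n_2}}{n_1+n_2}\,\bar f-\vp\big[ie^{-i\theta}z_\theta\big]\Big\|\leq C\delta.
\end{equation}
\end{theorem}

So as $\delta\to0$, the metric $\bar g$ becomes arbitrarily close, in the bi-Lipschitz sense, to the Einstein product. Its potential does not become small, because the small warping functions are multiplied by the large dimensions.
\smallskip

The proof is a bifurcation argument in which $\delta$ is the small parameter. The linearization of~\eqref{eq:fiber} is $\Delta+1$, and $1$ is the first eigenvalue of $\mc B$. So we look for $w_\alpha\approx\delta c_\alpha\vp[z_\alpha]$. By~\eqref{eq:base}, such warping functions deform the base at order $\delta$. That deformation is obstructed unless
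\[
z_1^2+z_2^2=0.
\]
This condition has no nonzero solution if there is only one fiber, and that is why we use two. If it holds, then the deformation can be written down explicitly (Lemma~\ref{particular}), and it shifts the first eigenvalue. Balancing the shift against the quadratic term in~\eqref{eq:fiber} gives the equation $8z_1^2+5e^{i\theta}\bar z_1=0$, which has the nondegenerate solution $z_\theta$ (Proposition~\ref{limit}). The implicit function theorem then applies.
\smallskip

Two of these ingredients have precedents. The idea of sending the dimension of a fiber to infinity is found in \S6 of~\cite{Per}, and in the study of quasi-Einstein metrics~\cite{Case}. For instance, the warped Einstein metrics of L\"u--Page--Pope~\cite{LPP} lead in that limit to the Koiso--Cao soliton. There the total space is Einstein and the limiting base is a nontrivial soliton; here the roles are reversed. The infinitesimal soliton deformations of $\CP^2$, and their quadratic obstruction, are those studied by Podest\`a--Spiro~\cite{PS} and Kr\"oncke~\cite{Kr}. The same cubic integral is responsible for the dynamic instability of $\CP^2$; see~\cite{KS}.

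\begin{remark}
We do not compute $n_*$, and our method says nothing about low dimensions such as $n=4$. Nor do our results conflict with rigidity theorems for products and generalized cylinders~\cite{CM,LZ,FL}, which concern a fixed dimension.
\end{remark}

\subsection{Applications}
\subsubsection{Many solitons on one manifold}
A product of Einstein manifolds can be divided into two fibers in many ways, and~\eqref{eq:potential} distinguishes the resulting solitons.

\begin{corollary}\label{many}
For every $N$, there exists $A$ such that $\CP^2\times(\mc S^2)^A$ carries $N$ pairwise nonhomothetic shrinking solitons that are not Einstein and have holonomy $\mr{SO}(4+2A)$.
\end{corollary}

\subsubsection{Singularities at spatial infinity}
It is shown in~\cite{CIKS} that a Type-I singularity at spatial infinity can have both a generalized cylinder and a non-soliton among its blowup limits. The soliton limits can themselves be numerous, and they need not be products of Einstein manifolds.

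\begin{theorem}\label{infinity}
Let $\gamma_1,\dots,\gamma_N$ be shrinking soliton metrics on one closed connected manifold $\mc M$, for example those of Corollary~\ref{many}. There is a complete Ricci flow $g(t)$, $0\leq t<1$, on $\mb R\times\mc M$ such that:
\begin{enumerate}[(a)]
\item $|\Rm|\leq C/(1-t)$ everywhere;
\item the curvature stays bounded on every compact subset of $\mb R\times\mc M$;
\item for each $i$, the shrinking soliton $\mb R\times(\mc M,\gamma_i)$ is the blowup limit along some essential blowup sequence.
\end{enumerate}
\end{theorem}

\section{Notation and preliminary identities}

\subsection{Notation}\label{sec:notation}
In Sections~2--3 and Appendix~\ref{app:CP2}, geometric quantities without decoration belong to $g_0$. Integrals are over $\mc B$, with its volume normalized to one. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $du^2=du\otimes du$. The Lichnerowicz Laplacian $\Delta_L$ has the sign for which $\Delta_L(\psi g_0)=(\Delta\psi)g_0$.

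We use three standard facts about $(\mc B,g_0)$.
\begin{enumerate}[(F1)]
\item The eigenvalues of $-\Delta$ on functions are $j(j+2)/3$, for $j\geq0$. The $j$th eigenspace $\mc E_j$ is an irreducible $\mr{SU}(3)$-module of dimension $(j+1)^3$. The space $\mc E_1$ consists of the functions $\xi^*H\xi/|\xi|^2$ with $H$ Hermitian and traceless.
\item As on any compact irreducible symmetric space, $\Delta$ and $\Delta_L$ are given by the Casimir operator~\cite{Koiso80}. That is, both equal $\sum_a\mc L_{X_a}^2$, for a suitably normalized orthonormal basis $\{X_a\}$ of the Killing fields.
\item Every symmetric $2$-tensor is uniquely a sum
\[
\psi g_0+k^{\mr{TT}}+\mc L_Xg_0,
\]
where $k^{\mr{TT}}$ is trace-free and divergence-free, and $X$ is determined up to a Killing field~\cite[4.57]{Besse}. The operator $\Delta_L$ preserves each summand. Moreover, $\CP^2$ has no infinitesimal Einstein deformations~\cite{Koiso80}, which means that $\Delta_L+1$ is invertible on the second summand.
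\end{enumerate}
The decomposition in (F3) is obtained by solving an elliptic equation for $X$, so it also holds in H\"older spaces.

Let $\G$ be the group of isometries of $\mc B$ generated by the diagonal torus and complex conjugation. A torus-invariant Killing field is diagonal, and conjugation reverses its sign. So there are no nonzero $\G$-invariant Killing fields. The $\G$-invariant part of $\mc E_1$ is the plane
\[
E=\{\vp[z]\colon z\in\mb C\}.
\]
We denote by $\Pi$ the $L^2$ projection onto $E$.

Let $\mb F^j$, $\mb V^j$, and $\mb T^j$ be the spaces of $\G$-invariant functions, vector fields, and symmetric $2$-tensors of class $C^{j,1/2}$. Let $\mb F^j_\perp=\mb F^j\cap\ker\Pi$, and let
\begin{equation}\label{eq:slice}
\mb S^j=\big\{k\in\mb T^j\colon \dv k=\tfrac14\,d\tr k\big\}
\end{equation}
be the space of tensors of the form $\psi g_0+k^{\mr{TT}}$. By (F3) and the absence of invariant Killing fields,
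\begin{equation}\label{eq:Korn}
\|X\|_{\mb V^2}\leq C\|\mc L_Xg_0\|_{\mb T^1}\qquad\mbox{for all }X\in\mb V^2.
\end{equation}

\subsection{Basic identities}
Define the tensor
\[
T=(d\re\zeta)^2+(d\im\zeta)^2.
\]
For all $z\in\mb C$, it satisfies
\begin{equation}\label{eq:rotate}
d\vp[z]^2+d\vp[iz]^2=|z|^2\,T.
\end{equation}
The next lemma contains all the numerical information that we need. We prove it in Appendix~\ref{app:CP2}.

\begin{lemma}\label{identities}
For $z,z'\in\mb C$ and $\vp\in E$, one has
\begin{subequations}
\begin{align}
\textstyle\int\vp[z]^2&=\tfrac18|z|^2,\label{eq:norm}\\
\Pi\big(\vp[z]\,\vp[z']\big)&=\tfrac15\,\vp\big[\,\overline{zz'}\,\big],\label{eq:product}\\
\Pi\lp T,\cv^2\vp\rp&=-\tfrac1{30}\,\vp,\label{eq:THess}\\
\Delta_LT&=-\tfrac83\,T+\tfrac16\,g_0.\label{eq:LT}
\end{align}
\end{subequations}
\end{lemma}

\subsection{Linearized equations}
Suppose that $g=g_0+\delta k$ and $Y=\delta Z$. By the usual variation formulas, the derivatives at $\delta=0$ of $\Rc[g]+\frac12\mc L_Yg-\frac12g$ and of $\Delta_gu-Y(u)$ are, respectively,
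\begin{align*}
\mc A(k,Z)&=-\tfrac12(\Delta_L+1)k+\tfrac12\mc L_Wg_0,\\
\mc D(k,Z)u&=-\lp k,\cv^2u\rp-\lp W,\cv u\rp,
\end{align*}
where
\[
W=Z+\dv k-\tfrac12\cv\tr k.
\]

\begin{lemma}\label{linear}
The operator $\mc A\colon\mb S^3\oplus\mb V^2\to\mb T^1$ is Fredholm of index zero, and it has the following properties.
\begin{enumerate}[(a)]
\item Its kernel is $\{(\beta g_0,\cv\beta)\colon\beta\in E\}$. For $\beta,\vp\in E$, one has
\[
\mc D(\beta g_0,\cv\beta)\vp=\beta\vp.
\]
\item If $\sum_\alpha d\vp[z_\alpha]\odot d\vp[z'_\alpha]$ lies in its range, then $\sum_\alpha z_\alpha z'_\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=\psi g_0+k^{\mr{TT}}$, then $W=Z-\cv\psi$, because $\dim\mc B=4$. So
\begin{equation}\label{eq:A-split}
\mc A(k,Z)=-\tfrac12\big((\Delta+1)\psi\big)g_0-\tfrac12(\Delta_L+1)k^{\mr{TT}}+\tfrac12\mc L_Wg_0.
\end{equation}
In the variables $(\psi,k^{\mr{TT}},W)$ and the decomposition (F3), this is the direct sum of $-\frac12(\Delta+1)\colon\mb F^3\to\mb F^1$ and two isomorphisms. This gives the index and the kernel. On the kernel, $W=0$, and so $\mc D(\beta g_0,\cv\beta)\vp=-\beta\Delta\vp=\beta\vp$. This proves~(a).

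For $\beta\in E$, let $\Theta=\beta g_0+2\cv^2\beta$. Since $\dv\cv^2\beta=d\Delta\beta+\frac12d\beta=-\frac12d\beta$, the tensor $\Theta$ is divergence-free. It is thus $L^2$-orthogonal to the last term of~\eqref{eq:A-split}. It is orthogonal to the second term because that term is trace-free and divergence-free, and to the first because $\tr\Theta=2\beta\in E$.

If $\vp\in E$, then $|\cv\vp|^2=\frac12\Delta(\vp^2)+\vp^2$, so that $\int\beta|\cv\vp|^2=\frac12\int\beta\vp^2$. Also, $\dv(d\vp^2)=\frac12d(|\cv\vp|^2-\vp^2)$. Integrating by parts, we get
\[
\int\lp d\vp^2,\Theta\rp=\int\beta|\cv\vp|^2-\int\beta\big(|\cv\vp|^2-\vp^2\big)=\int\beta\vp^2.
\]
By polarization, the hypothesis of~(b) implies that $\sum_\alpha\Pi(\vp[z_\alpha]\vp[z_\alpha'])=0$. Now apply~\eqref{eq:product}.
\end{proof}

\begin{lemma}\label{particular}
There exists $(k_*,Z_*)\in\mb S^3\oplus\mb V^2$ such that
\[
\mc A(k_*,Z_*)=T\qquad\mbox{and}\qquad\Pi\,\mc D(k_*,Z_*)\vp=-\tfrac4{25}\,\vp\quad\mbox{for all }\vp\in E.
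\]
\end{lemma}

\begin{proof}
Let $k=\frac65T-\frac15g_0$, and choose $Z_*$ so that $W=0$ for the pair $(k,Z_*)$. By~\eqref{eq:LT},
\[
(\Delta_L+1)k=\tfrac65\big(-\tfrac53T+\tfrac16g_0\big)-\tfrac15g_0=-2T.
\]
So $\mc A(k,Z_*)=T$. By~\eqref{eq:THess},
\[
\Pi\,\mc D(k,Z_*)\vp=-\tfrac65\,\Pi\lp T,\cv^2\vp\rp+\tfrac15\Delta\vp=\big(\tfrac1{25}-\tfrac15\big)\vp=-\tfrac4{25}\vp.
\]

It remains to move $k$ into $\mb S^3$. By (F3), there is a smooth invariant vector field $X$ such that $k_*=k-\mc L_Xg_0\in\mb S^3$. Diffeomorphism invariance gives $\mc A(\mc L_Xg_0,0)=0$ and
\[
\mc D(\mc L_Xg_0,0)\vp=X(\Delta\vp)-\Delta(X\vp)=-(\Delta+1)(X\vp).
\]
The last expression is annihilated by $\Pi$. So both identities survive the replacement of $k$ by $k_*$.
\end{proof}

\section{Analysis}
We first rescale~\eqref{eq:system} so that it has a limit as $\delta\to0$. We then solve the limiting system and show that our solution is nondegenerate. In Sections~\ref{sec:rescaled}--\ref{sec:limit}, we treat $\delta$ and $\theta$ as independent real parameters.

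\subsection{A rescaled system}\label{sec:rescaled}
Define Banach spaces
\[
\mb X=\mb S^3\oplus\mb V^2\oplus\mb C^2\oplus(\mb F^3_\perp)^2
\qquad\mbox{and}\qquad
\mb Y=\mb T^1\oplus(\mb F^1)^2.
\]
Given $\mathbf x=(k,Z,z_1,z_2,v_1,v_2)\in\mb X$, we set
\begin{equation}\label{eq:substitution}
g=g_0+\delta k,\qquad Y=\delta Z,\qquad u_\alpha=\vp[z_\alpha]+\delta v_\alpha,\qquad w_\alpha=\delta c_\alpha u_\alpha.
\end{equation}
Let $\eta$ be the entire function defined by $\frac12(e^{-2w}-1)=-w+w^2\eta(w)$, so that $\eta(0)=1$. For small $\delta\neq0$, define $\Phi(\delta,\theta,\mathbf x)=(\Phi_0,\Phi_1,\Phi_2)\in\mb Y$ by
\begin{align*}
\Phi_0&=\delta^{-1}\big(\Rc[g]-\tfrac12g\big)+\tfrac12\mc L_Zg-du_1^2-du_2^2,\\
\Phi_\alpha&=\delta^{-1}(\Delta_g+1)u_\alpha-Z(u_\alpha)-c_\alpha u_\alpha^2\,\eta(\delta c_\alpha u_\alpha),\qquad(\alpha=1,2).
\end{align*}
If $\delta$ and $\theta$ are given by~\eqref{eq:parameters}, then $n_\alpha\,dw_\alpha^2=\delta\,du_\alpha^2$. In that case, $\Phi=0$ if and only if~\eqref{eq:substitution} solves~\eqref{eq:system}.

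The expressions $\Rc[g]-\frac12g$ and $(\Delta_g+1)u_\alpha$ are smooth functions of $(\delta,\mathbf x)$ with values in $\mb T^1$ and $\mb F^1$, and they vanish identically at $\delta=0$. Hence $\Phi$ extends smoothly across $\delta=0$, where it is given by
\begin{subequations}\label{eq:limit}
\begin{align}
\Phi_0&=\mc A(k,Z)-d\vp[z_1]^2-d\vp[z_2]^2,\label{eq:limit-base}\\
\Phi_\alpha&=(\Delta+1)v_\alpha+\mc D(k,Z)\vp[z_\alpha]-c_\alpha\vp[z_\alpha]^2.\label{eq:limit-fiber}
\end{align}
\end{subequations}

The zeros of $\Phi$ have only finite regularity \emph{a priori}. The next lemma deals with this.

\begin{lemma}\label{smooth}
There exists $\varepsilon_0>0$ such that the following holds. If $(g,Y,w_1,w_2)$ solves~\eqref{eq:system}, with $g-g_0\in\mb S^3$, $Y\in\mb V^2$, $w_\alpha\in\mb F^3$, and $\|g-g_0\|_{C^0}<\varepsilon_0$, then it is smooth.
\end{lemma}

\begin{proof}
Append to~\eqref{eq:system} the first-order equation for $g-g_0$ in~\eqref{eq:slice}. The result is a system of $16$ equations in $16$ unknowns. Give the unknowns $g,Y,w_\alpha$ the weights $2,1,2$, give equations~\eqref{eq:system} the weight $0$, and give the appended equation the weight $-1$. The principal symbol, in the sense of Douglis--Nirenberg, depends only on the value of $g$.

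Suppose that $g=g_0$, and that $(\hat k,\hat Y,\hat w)$ is in the kernel of the symbol at a covector $\sigma\neq0$. Equation~\eqref{eq:fiber} gives $\hat w=0$. Equation~\eqref{eq:base} shows that $\hat k=\sigma\otimes\rho+\rho\otimes\sigma$ for some covector $\rho$. The appended equation then reads $|\sigma|^2\rho+\frac12\lp\sigma,\rho\rp\sigma=0$, which forces $\rho=0$. So $\hat k=0$. Now~\eqref{eq:base} gives $\sigma\odot\hat Y=0$, and hence $\hat Y=0$.

Thus the system is elliptic whenever $g$ is $C^0$-close to $g_0$. The interior regularity theory for nonlinear elliptic systems~\cite[Chapter~6]{Morrey} gives the claim.
\end{proof}

\subsection{The limiting system}\label{sec:limit}

\begin{prop}\label{limit}
For $\theta\in[0,\pi/4]$, there is a point $\mathbf x_\theta\in\mb X$ that depends smoothly on $\theta$, has $z_1=z_\theta$ and $z_2=iz_\theta$, and satisfies $\Phi(0,\theta,\mathbf x_\theta)=0$. The derivative $D_{\mathbf x}\Phi(0,\theta,\mathbf x_\theta)\colon\mb X\to\mb Y$ is an isomorphism.
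\end{prop}

\begin{proof}
\emph{Step 1. Existence.} For $(z,s)\in\mb C^2$, let
\[
P(z,s)=|z|^2(k_*,Z_*)+\big(\vp[s]g_0,\cv\vp[s]\big).
\]
We take $(k,Z)=P(z,s)$, $z_1=z$, and $z_2=iz$. Then~\eqref{eq:limit-base} vanishes for all $(z,s)$, by~\eqref{eq:rotate} and Lemmas~\ref{linear}--\ref{particular}.

The projection $\Pi\Phi_\alpha$ of~\eqref{eq:limit-fiber} does not involve $v_\alpha$. By the same lemmas and~\eqref{eq:product}, it is
\[
\Pi\Phi_\alpha=\vp\Big[-\tfrac4{25}|z|^2z_\alpha+\tfrac15\,\bar s\,\bar z_\alpha-\tfrac15\,c_\alpha\bar z_\alpha^2\Big].
\]
Substituting $z_1=z$ and $z_2=iz$, we get
\begin{equation}\label{eq:reduced}
\Pi\Phi_1=\tfrac15\,\vp\big[\bar z\,G_1(z,s)\big]
\qquad\mbox{and}\qquad
\Pi\Phi_2=\tfrac15\,\vp\big[i\bar z\,G_2(z,s)\big],
\end{equation}
where
\[
G_1=-\tfrac45z^2+\bar s-c_1\bar z
\qquad\mbox{and}\qquad
G_2=-\tfrac45z^2-\bar s-ic_2\bar z.
\]
Because $c_1+ic_2=e^{i\theta}$, we have
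\begin{equation}\label{eq:sum}
G_1+G_2=-\tfrac85z^2-e^{i\theta}\bar z
\qquad\mbox{and}\qquad
G_1-G_2=2\bar s-e^{-i\theta}\bar z.
\end{equation}
Both vanish at $z=z_\theta=-\frac58e^{i\theta/3}$ and $s=\frac12e^{i\theta}z_\theta$. With these values, $\Pi\Phi_\alpha=0$. So there is a unique $v_\alpha\in\mb F^3_\perp$ that makes~\eqref{eq:limit-fiber} vanish. This defines $\mathbf x_\theta$.
\smallskip

\emph{Step 2. The index.} Consider the operator that sends $\dot{\mathbf x}\in\mb X$ to
\[
\Big(\mc A(\dot k,\dot Z),\ \big\{(\Delta+1)(\vp[\dot z_\alpha]+\dot v_\alpha)+\mc D(\dot k,\dot Z)\vp[z_\alpha]\big\}_{\alpha=1,2}\Big).
\]
It is block triangular, with diagonal blocks $\mc A$ and two copies of $\Delta+1\colon\mb F^3\to\mb F^1$. So it is Fredholm of index zero. It differs from $D_{\mathbf x}\Phi(0,\theta,\mathbf x_\theta)$ only by terms that depend on $(\dot z_1,\dot z_2)$, hence by an operator of finite rank. It therefore suffices to show that $D_{\mathbf x}\Phi(0,\theta,\mathbf x_\theta)$ is injective.
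\smallskip

\emph{Step 3. Injectivity.} Let $\dot{\mathbf x}$ be in the kernel. Linearizing~\eqref{eq:limit-base} gives
\[
\mc A(\dot k,\dot Z)=2\sum_\alpha d\vp[z_\alpha]\odot d\vp[\dot z_\alpha].
\]
By Lemma~\ref{linear}(b), we have $z_\theta\dot z_1+iz_\theta\dot z_2=0$. So $\dot z_1=\dot z$ and $\dot z_2=i\dot z$ for some $\dot z\in\mb C$.

Since~\eqref{eq:limit-base} vanishes along the family in Step~1, the derivative $DP(\dot z,0)$ solves the same equation as $(\dot k,\dot Z)$. By Lemma~\ref{linear}(a), it follows that $(\dot k,\dot Z)=DP(\dot z,\dot s)$ for some $\dot s\in\mb C$. Thus $(\dot k,\dot Z,\dot z_1,\dot z_2)$ is tangent to that family, and we may differentiate~\eqref{eq:reduced}. Because $G_1=G_2=0$ at our solution and $z_\theta\neq0$, we get $DG_1(\dot z,\dot s)=DG_2(\dot z,\dot s)=0$. By~\eqref{eq:sum}, this means that
\[
\tfrac{16}5z_\theta\,\dot z+e^{i\theta}\,\overline{\dot z}=0
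\qquad\mbox{and}\qquad
2\,\overline{\dot s}=e^{-i\theta}\,\overline{\dot z}.
\]
Since $|\frac{16}5z_\theta|=2$, the first equation gives $2|\dot z|=|\dot z|$. So $\dot z=\dot s=0$, and therefore $(\dot k,\dot Z)=0$. The linearization of~\eqref{eq:limit-fiber} now reads $(\Delta+1)\dot v_\alpha=0$. Hence $\dot v_\alpha=0$.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{main}]
We apply the implicit function theorem along the compact curve $\{\mathbf x_\theta\colon0\leq\theta\leq\pi/4\}$ of Proposition~\ref{limit}. It yields constants $\delta_0>0$ and $C$ such that for all $\delta\in(0,\delta_0]$ and $\theta\in[0,\pi/4]$, there is a zero $\mathbf x$ of $\Phi(\delta,\theta,\cdot)$ with $\|\mathbf x-\mathbf x_\theta\|_{\mb X}\leq C\delta$. We decrease $\delta_0$ below as needed.

Take $n_*\geq2/\delta_0$, and let $\delta$ and $\theta$ be as in~\eqref{eq:parameters}. Then~\eqref{eq:substitution} is a solution of~\eqref{eq:system}. It is smooth by Lemma~\ref{smooth}. It satisfies $\|Y\|_{\mb V^2}\leq C\delta$, as well as the estimates for $g$, $w_1$, and $w_2$ in~\eqref{eq:estimate}.

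We next show that $Y$ is a gradient. By Perelman~\cite[\S3]{Per}, every closed Ricci soliton is a gradient soliton. So $\bar Y=\bar\cv\bar f+K$ for some function $\bar f$ and some Killing field $K$ of $\bar g$. Put $\Sigma=n_1w_1+n_2w_2$. Taking the divergence, we find that
\[
\Delta_{\bar g}\bar f=e^{-\Sigma}\dv_g\big(e^\Sigma\bar Y\big).
\]
On functions of $\mc B$, one has $\Delta_{\bar g}=e^{-\Sigma}\dv_g(e^\Sigma\cv^g\,\cdot\,)$. So this equation has a $\G$-invariant solution defined on $\mc B$. Since harmonic functions on $\mc M$ are constant, $\bar f$ is such a solution.

It follows that $K$ is a $\G$-invariant vector field on $\mc B$ with $\mc L_Kg=0$. By~\eqref{eq:Korn},
\[
\|K\|_{\mb V^2}\leq C\|\mc L_K(g_0-g)\|_{\mb T^1}\leq C\delta\|K\|_{\mb V^2}.
\]
So $K=0$ if $\delta_0$ is small. Hence $Y=\cv^gf$ with $f=\bar f-\Sigma$. Adding a constant so that $\int f=0$, we get $\|f\|_{C^3}\leq C\delta$. This completes the proof of~\eqref{eq:estimate}.

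Finally, $n_\alpha w_\alpha=u_\alpha/c_\alpha$, and so
\[
c_1c_2\bar f=c_2u_1+c_1u_2+c_1c_2f=\vp\big[(c_2+ic_1)z_\theta\big]+O(\delta).
\]
This is~\eqref{eq:potential}, because $c_1c_2=\sqrt{n_1n_2}/(n_1+n_2)$ and $c_2+ic_1=ie^{-i\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
Let $\bar g$ be given by Theorem~\ref{main}. We increase $n_*$ if necessary.

By~\eqref{eq:potential}, the potential $\bar f$ is not constant. If $\bar g$ were Einstein, then $\Delta_{\bar g}\bar f$ would be constant, hence zero, and $\bar f$ would be constant. So $\bar g$ is not Einstein.

To find the holonomy, we work over the point $o=[1:0:0]$. In the affine chart $\xi_0=1$, one has
\[
\zeta=1+(\omega-1)|\xi_1|^2+(\omega^2-1)|\xi_2|^2+O\big(|\xi_1|^4+|\xi_2|^4\big).
\]
So for $z\neq0$, the Hessian of $\vp[z]$ at $o$ is nondegenerate unless $\arg z\equiv\pm\pi/3$ modulo $\pi$. Modulo $\pi$, we have $\arg z_\theta\in[0,\pi/12]$ and $\arg(iz_\theta)\in[\pi/2,7\pi/12]$. Thus $\cv^2\vp[z_\theta]$ and $\cv^2\vp[iz_\theta]$ are nondegenerate at $o$, uniformly in $\theta$. By~\eqref{eq:estimate}, the tensors
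\[
H_\alpha=\cv_g^2w_\alpha+dw_\alpha^2=\delta c_\alpha\big(\cv^2\vp[z_\alpha]+O(\delta)\big),\qquad(z_1,z_2)=(z_\theta,iz_\theta),
\]
are also nondegenerate at $o$.

The holonomy algebra at a point contains the image of the curvature operator. By~\eqref{eq:mixed}, at any point over $o$, that image contains $X\wedge V$ for all $X$ tangent to $\mc B$ and all $V$ tangent to $\mc F_1\times\mc F_2$. If $X,X'$ and $V,V'$ are orthonormal pairs of these two kinds, then
\[
[X\wedge V,X'\wedge V]=\pm X\wedge X'\qquad\mbox{and}\qquad[X\wedge V,X\wedge V']=\pm V\wedge V'.
\]
So the holonomy algebra is $\mathfrak{so}(n)$. In particular, $\bar g$ is not locally K\"ahler and not locally a product. The last assertion of the theorem follows by taking the fibers to be round spheres.
\end{proof}

\section{Applications}

\subsection{Many solitons on one manifold}

\begin{proof}[Proof of Corollary~\ref{many}]
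Consider a closed shrinking soliton with $\Rc+\bar\cv^2\bar f=\frac12\bar g$. Its average scalar curvature is $n/2$, so the homothety class determines the scale. The metric then determines $\bar f$ up to a constant. Therefore the variance $\mc V$ of $\bar f$, with respect to the probability measure proportional to $e^{-\bar f}\,dV_{\bar g}$, is a homothety invariant.

For the solitons of Theorem~\ref{main}, this measure projects to a multiple of $e^{-f}\,dV_g$ on $\mc B$. So by~\eqref{eq:estimate}, \eqref{eq:potential}, and~\eqref{eq:norm},
\[
\mc V=\frac{25}{512}\,\frac{(n_1+n_2)^2}{n_1n_2}\,\big(1+O(\delta)\big).
\]

Let $A=2N\ell$. For $j\in\{1,\dots,N\}$, apply Theorem~\ref{main} with $\mc F_1=(\mc S^2)^{j\ell}$ and $\mc F_2=(\mc S^2)^{(2N-j)\ell}$. As $\ell\to\infty$, the invariant of the $j$th soliton tends to
\[
\frac{25}{128}\,\frac{N^2}{j(2N-j)}.
\]
These $N$ numbers are distinct, so the solitons are pairwise nonhomothetic for large $\ell$. The remaining properties were shown in the proof of Theorem~\ref{existence}.
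\end{proof}

\subsection{Singularities at spatial infinity}
Following~\cite{EMT}, we call $(p_j,t_j)$ an \emph{essential blowup sequence} for a flow on $[0,1)$ if $t_j\to1$ and $|\Rm|(p_j,t_j)\geq c/(1-t_j)$ for some $c>0$. We prove Theorem~\ref{infinity} by letting the cross-section of $\mb R\times\mc M$ vary very slowly along the axis.

We say that two metrics on $\mb R\times\mc M$ are \emph{$m$-close at $x_0$} if they differ by at most $1/m$ in $C^m([x_0-m,x_0+m]\times\mc M)$. This norm is taken with respect to a fixed product metric.

\begin{lemma}\label{locality}
Let $\mc H$ be a $C^\infty$-compact set of metrics $h$ on $\mc M$ whose Ricci flows $h(t)$ exist on $[0,1]$. For every $m$, there exists $\ell$ with the following property.

Let $g(t)$, $0\leq t<T\leq1$, be a complete Ricci flow on $\mb R\times\mc M$ with bounded curvature on compact time intervals. If $g(0)$ is $\ell$-close at $x_0$ to $dx^2+h$ for some $h\in\mc H$, then $g(t)$ is $m$-close at $x_0$ to $dx^2+h(t)$ for all $t\in[0,T)$.
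\end{lemma}

\begin{proof}
Suppose not. After translating in $x$ and passing to a subsequence, we get counterexamples $g_j(t)$, $0\leq t<T_j$, such that $h_j\to h\in\mc H$ and $g_j(0)\to dx^2+h$ smoothly on compact sets. The flows $h_j(t)$ converge smoothly to $h(t)$ on $[0,1]$.

We use the following form of pseudolocality~\cite{Per,CTY,Lu}. If a complete flow with bounded curvature initially satisfies $|\Rm|\leq r^{-2}$ on a ball of radius $r$ and volume at least $vr^d$, where $d$ is the dimension, then $|\Rm|\leq(\varepsilon r)^{-2}$ at the center of that ball for $t\leq(\varepsilon r)^2$. Here $\varepsilon=\varepsilon(d,v)$.

The metrics $dx^2+h(t)$ have uniformly bounded geometry. So there exist $\tau>0$ and $C$, depending only on $h(\cdot)$, such that on any compact set and for all large $j$, one has $|\Rm[g_j]|\leq C$ for $t<\min\{T_j,\tau\}$. By local derivative estimates, a subsequence converges smoothly on compact sets, uniformly for such $t$. The limit is a complete flow with bounded curvature that starts at $dx^2+h$. By Chen--Zhu uniqueness~\cite{CZ}, it is $dx^2+h(t)$.

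We repeat this argument, with the same $\tau$, finitely many times. It shows that $g_j(t)-(dx^2+h_j(t))\to0$ smoothly on compact sets, uniformly in $t\in[0,T_j)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinity}]
Normalize each $\gamma_i$ to have soliton constant $\frac12$. The flow from $a\gamma_i$ is then isometric to $(a-t)\gamma_i$. Fix $\Lambda\geq2$ so large that the flows from all convex combinations of $\Lambda\gamma_1,\dots,\Lambda\gamma_N$ exist on $[0,1]$ with $|\Rm|\leq1$.

Let $i(j)$ cycle through $1,\dots,N$. Moving along these convex combinations and along the segments $\{a\gamma_i\colon1<a\leq\Lambda\}$, we obtain a smooth path of metrics $h_s$, $s\geq0$, such that
\[
h_j=(1+j^{-2})\,\gamma_{i(j)}\qquad\mbox{for all integers }j\geq1.
\]
Each flow $h_s(t)$ exists on $[0,1]$ and satisfies $|\Rm|\leq C/(1-t)$, with $C$ independent of $s$.

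For $j\geq0$, let $\mc H_j=\{h_s\colon|s-j|\leq1\}$. Choose $m_j$ so large that the following hold for all $t\in[0,1]$.
\begin{enumerate}[(i)]
\item If a metric is $m_j$-close at $x_0$ to $dx^2+h(t)$ with $h\in\mc H_j$, then its curvature on $\{x_0\}\times\mc M$ is at most $1+2\max|\Rm[h(t)]|$.
\item If $j\geq1$ and a metric $g$ is $m_j$-close at $x_0$ to $\hat g=dx^2+h_j(t)$, then $jg$ is within $1/j$ of $j\hat g$ in the $C^j$ norm of $j\hat g$, on $[x_0-j,x_0+j]\times\mc M$.
\end{enumerate}
Let $\ell_j\geq m_j$ be given by Lemma~\ref{locality} for $\mc H_j$ and $m_j$.

Next, choose a smooth nondecreasing function $s\colon\mb R\to[0,\infty)$ that vanishes for $x\leq0$ and tends to infinity as $x\to\infty$. We require that
\[
g_{\mr{init}}=dx^2+h_{s(x)}
\]
is $\ell_j$-close at $x_0$ to $dx^2+h_{s(x_0)}$ whenever $|s(x_0)-j|\leq1$. To arrange this, let $s$ rise from each integer to the next along a fixed smooth step that is stretched over a sufficiently long interval, and separate the steps by sufficiently long intervals on which $s$ is constant.

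By~(i), the complete metric $g_{\mr{init}}$ has bounded curvature. Let $g(t)$ be its maximal Ricci flow with bounded curvature on compact time intervals~\cite{Shi}. Lemma~\ref{locality} and~(i) give
\[
\max_{\{x\}\times\mc M}|\Rm[g(t)]|\leq1+2\max_{\mc M}|\Rm[h_{s(x)}(t)]|\leq\frac{1+2C}{1-t}
\]
for all $t<1$ at which the flow exists. So it exists on $[0,1)$, and (a) holds. The middle quantity is bounded uniformly in $t$ for $x$ in a compact set. This proves~(b).

Finally, fix $i$ and consider those $j$ with $i(j)=i$. Choose $x_j$ with $s(x_j)=j$, choose $p_j\in\{x_j\}\times\mc M$, and let $t_j=1-1/j$. By~(ii), the rescaled flows $j\,g(1+t/j)$, based at $p_j$, are asymptotic to flows whose time slices are isometric to $dy^2+(j^{-1}-t)\gamma_i$. So a subsequence converges to the shrinking soliton $\mb R\times(\mc M,\gamma_i)$. A closed shrinking soliton has positive scalar curvature, so $(p_j,t_j)$ is an essential blowup sequence. This proves~(c).
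\end{proof}

\appendix

\section{Curvatures of doubly-warped products}\label{app:curv}
Let $\bar g$ be as in~\eqref{eq:ansatz}, and let $H_\alpha=\cv_g^2w_\alpha+dw_\alpha^2$. We quote the classical warped-product formulas; see~\cite[\S9.J]{Besse} or Appendix~A of~\cite{CIKS}. If $X$ is tangent to $\mc B$ and $V$ is tangent to $\mc F_\alpha$, then the curvature operator of $\bar g$ acts by
\begin{equation}\label{eq:mixed}
X\wedge V\longmapsto-H_\alpha(X)\wedge V.
\end{equation}
The Ricci tensor is block diagonal, with
\begin{align*}
\Rc[\bar g]\big|_{\mc B}&=\Rc[g]-\sum_\alpha n_\alpha H_\alpha,\\
\Rc[\bar g]\big|_{\mc F_\alpha}&=\Big(\tfrac12e^{-2w_\alpha}-\Delta_gw_\alpha-\sum_\beta n_\beta\lp dw_\beta,dw_\alpha\rp_g\Big)\,e^{2w_\alpha}g_{\mc F_\alpha}.
\end{align*}
For the vector field $\bar Y$ in~\eqref{eq:ansatz}, the Lie derivative is also block diagonal, with
\begin{align*}
\tfrac12\mc L_{\bar Y}\bar g\big|_{\mc B}&=\tfrac12\mc L_Yg+\sum_\alpha n_\alpha\cv_g^2w_\alpha,\\
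\tfrac12\mc L_{\bar Y}\bar g\big|_{\mc F_\alpha}&=\Big(Y(w_\alpha)+\sum_\beta n_\beta\lp dw_\beta,dw_\alpha\rp_g\Big)\,e^{2w_\alpha}g_{\mc F_\alpha}.
\end{align*}
Adding the corresponding blocks and equating them to those of $\frac12\bar g$, one obtains system~\eqref{eq:system}.

\section{Calculations on the complex projective plane}\label{app:CP2}
Here we prove Lemma~\ref{identities}. We extend $\lp\cdot,\cdot\rp$ and $\Pi$ complex linearly.

\subsection{Derivatives and averages}
On the unit sphere $\mc S^5\subset\mb C^3$, the functions $x_j=|\xi_j|^2$ satisfy
\[
\Delta_{\mc S^5}x_j=4-12x_j\qquad\mbox{and}\qquad\lp\cv x_j,\cv x_l\rp_{\mc S^5}=4(x_j\delta_{jl}-x_jx_l).
\]
The Hopf map is a Riemannian submersion onto $(\mc B,g_0/12)$ with totally geodesic fibers. Since $\zeta=\sum_j\omega^jx_j$, it follows that
\begin{equation}\label{eq:zeta}
\Delta\zeta=-\zeta,\qquad
\lp\cv\zeta,\cv\zeta\rp=\tfrac13(\bar\zeta-\zeta^2),\qquad
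\lp\cv\zeta,\cv\bar\zeta\rp=\tfrac13(1-|\zeta|^2).
\end{equation}
From these, one computes that
\begin{align}
\Delta|\zeta|^2&=\tfrac23-\tfrac83|\zeta|^2,\label{eq:E2}\\
\Delta\zeta^3&=2|\zeta|^2-5\zeta^3,\notag\\
\Delta|\zeta|^4&=\tfrac83|\zeta|^2+\tfrac43\re\zeta^3-8|\zeta|^4.\notag
\end{align}
Integrating these in turn gives
\[
\int|\zeta|^2=\frac14,\qquad\int\zeta^3=\frac1{10},\qquad\int|\zeta|^4=\frac1{10}.
\]
A cyclic permutation of the coordinates is an isometry that multiplies $\zeta$ by $\omega$. So $\int\zeta^j\bar\zeta^l=0$ unless $3$ divides $j-l$. This proves~\eqref{eq:norm}.

It also shows that $\Pi u=4\zeta\int u\bar\zeta+4\bar\zeta\int u\zeta$,  and hence that
\begin{equation}\label{eq:projections}
\Pi\zeta^2=\tfrac25\bar\zeta,\qquad\Pi|\zeta|^2=0,\qquad\Pi\big(\zeta|\zeta|^2\big)=\tfrac25\zeta.
\end{equation}
Since $\vp[z]=\frac12(\bar z\zeta+z\bar\zeta)$, we get
\[
\Pi\big(\vp[z]\vp[z']\big)=\tfrac1{10}\big(\overline{zz'}\,\bar\zeta+zz'\zeta\big).
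\]
This is~\eqref{eq:product}.

\subsection{Contraction with the Hessian}
We have $\lp T,\cv^2\zeta\rp=\cv^2\zeta(\cv\zeta,\cv\bar\zeta)$. By~\eqref{eq:zeta},
\[
\cv^2\zeta(\cv\zeta,\cdot)=\tfrac12\,d\lp\cv\zeta,\cv\zeta\rp=\tfrac16\big(d\bar\zeta-2\zeta\,d\zeta\big).
\]
Evaluating on $\cv\bar\zeta$ and using~\eqref{eq:zeta} again gives
\[
\lp T,\cv^2\zeta\rp=\tfrac1{18}\big(2\zeta|\zeta|^2-\bar\zeta^2-\zeta\big).
\]
By~\eqref{eq:projections}, the projection of this function is $\frac1{18}\big(\frac45-\frac25-1\big)\zeta=-\frac1{30}\zeta$. Taking real and imaginary parts proves~\eqref{eq:THess}.

\subsection{The Lichnerowicz Laplacian}
On the $36$-dimensional module $\mr{Sym}^2\mc E_1$, consider the $\mr{SU}(3)$-equivariant linear maps defined by
\[
\mathsf M(\vp\cdot\psi)=\vp\psi\qquad\mbox{and}\qquad\mathsf P(\vp\cdot\psi)=d\vp\odot d\psi.
\]
The element $\re\zeta\cdot\re\zeta+\im\zeta\cdot\im\zeta$ is sent to $|\zeta|^2$ by $\mathsf M$ and to $T$ by $\mathsf P$.

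By~\eqref{eq:E2}, the function $|\zeta|^2$ is the sum of $\frac14\in\mc E_0$ and a nonzero element of $\mc E_2$. By~\eqref{eq:product}, the function $(\re\zeta)^2$ has a nonzero component in $\mc E_1$. The image of $\mathsf M$ is a submodule, so it is $\Delta$-invariant by (F2). By (F1), it therefore contains $\mc E_0\oplus\mc E_1\oplus\mc E_2$, which has dimension $1+8+27=36$. Thus $\mathsf M$ is an isomorphism onto that space.

The map $\mathsf P\mathsf M^{-1}$ is equivariant, so by (F2) it intertwines $\Delta$ and $\Delta_L$. Applying it to the two components of $|\zeta|^2$, we get $T=T_0+T_2$, where $T_0$ is $\mr{SU}(3)$-invariant and $\Delta_LT_2=-\frac83T_2$.

An invariant symmetric tensor is a constant multiple of $g_0$. Moreover, $\int\tr T_2=0$, while $\int\tr T=\frac13\int(1-|\zeta|^2)=\frac14$. So $T_0=\frac1{16}g_0$, and
\[
\Delta_LT=-\tfrac83\big(T-\tfrac1{16}g_0\big).
\]
This is~\eqref{eq:LT}, and the proof of Lemma~\ref{identities} is complete.

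\end{document}
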